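# Polynomial-time algorithms, dimension-free robustness, and consistency for clustering with heavy-tailed elliptical mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finite mixtures of normal scale mixtures, such as multivariate $t$ or Cauchy distributions, are a standard model for robust clustering. We show that for any fixed number of clusters they can be estimated in polynomial time. Centers, scatter matrices, proportions and radial laws are all unknown, the clusters may overlap arbitrarily, and no moments are required. Under contamination of size $\eta$, the fitted mixture is within total variation distance $C\eta^c$ of the true one, where $C$ and $c$ depend only on the number of clusters. Above a fixed dimension, centers and shapes are recovered with an error of the same form, and separated clusters are classified almost without error. The main tool is a reduction that turns heavy-tailed data into data from a Gaussian mixture.

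## 1 Introduction

A common way to cluster multivariate data is to fit a Gaussian mixture and read each component as a cluster. Heavy tails and outliers can ruin such a fit (Hennig, 2004). Coretto and Hennig (2017) study one remedy, the robust improper maximum likelihood estimator (RIMLE). They establish its existence, its consistency for the maximizer of a population pseudo-likelihood, and a breakdown condition, and they give a monotone algorithm. However, the population maximizer need not describe the clusters that generated the data, and the algorithm need not find the maximizer. The underlying question is whether clusters that are only roughly Gaussian can be recovered, in the presence of outliers, by a computation that stays feasible in high dimension. We answer it for elliptical clusters with arbitrary heavy tails. The number $G$ of clusters is fixed throughout.

Earlier work falls into two groups. The first provides flexible methods without global computational guarantees. It includes noise components (Banfield and Raftery, 1993), trimming (García-Escudero et al., 2008), $t$-mixtures (Peel and McLachlan, 2000) and semiparametric elliptical mixtures (Feng and Zhuang, 2026). For elliptical mixtures, Holzmann et al. (2006) treat identifiability, Coretto and Hennig (2023) consistency, and Lu (2021) sample complexity when the generators come from a known finite set.

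The second group provides polynomial-time algorithms for more rigid models. Moitra and Valiant (2010) and Belkin and Sinha (2010) learn Gaussian mixtures by the method of moments. Liu and Moitra (2021) and Bakshi et al. (2022) do so under contamination, the latter with no assumptions on the Gaussians. For heavy tails, Dasgupta et al. (2005) and Chaudhuri and Rao (2008) need independent coordinates and separated centers. Kalavasis et al. (2026) avoid separation for translates of one known law with a slowly decaying characteristic function. Novikov (2025) robustly estimates the scatter of a single elliptical distribution. We know of no earlier polynomial-time algorithm for unknown scatter matrices and overlapping heavy-tailed clusters, even for two Cauchy clusters without outliers.

Our main result, Theorem 2, extends the guarantee of Bakshi et al. (2022) from Gaussians to all normal scale mixtures. Each cluster has its own unknown, nonparametric radial law. No separation, minimum proportion or eigenvalue ratio enters the error bound. Theorem 1 converts this into a dimension-free bound for centers and shapes. The Gaussian algorithm is used as a subroutine. The main new step makes it applicable by trimming to a thin shell and combining suitably selected pairs of observations.

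Section 2 illustrates the difficulties and Section 3 gives definitions. Section 4 reduces the high-dimensional problem to the Gaussian one. Section 5 proves stability of centers and shapes. Section 6 treats the remaining dimensions and proves the main result. Section 7 derives consequences for robustness and clustering, and Section 8 concludes.

## 2 Artificial examples

Consider two Cauchy clusters in $\mathbb R^p$ with center $0$ and shapes $I$ and $I+p^{-1/2}H$, where $H$ is diagonal with equally many entries $1$ and $-1$. There are no moments to match. The shapes are at Frobenius distance one, but marginals of any fixed dimension differ by only $O(p^{-1/2})$. A small amount of contamination therefore hides the difference from every low-dimensional projection.

One might remove the tails by rescaling each observation to a Gaussian radius. To see why this fails, take two $t$ clusters with centers $\pm e_1$ and shape $\operatorname{diag}(\sigma^2,1,\dots,1)$, with $\sigma$ tiny. Rescaling smears the first coordinate by much more than $\sigma$, and the result is not a Gaussian mixture. Our reduction therefore uses only selection and fixed linear combinations.

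## 3 Basic definitions

### 3.1 Scale mixtures and clustering

Let $Z\sim N(0,I_p)$, let $V>0$ be independent of $Z$ with law $\nu$, and let $\Sigma$ be positive definite. The *normal scale mixture* $\mathrm{SM}(\mu,\Sigma,\nu)$ is the law of $\mu+\sqrt V\,\Sigma^{1/2}Z$. Apart from atoms at the center, these are exactly the elliptical laws whose characteristic generator is valid in every dimension (Schoenberg, 1938). They include the Gaussian, $t$, Cauchy, Laplace, slash, elliptical stable and contaminated normal laws. A *$G$-mixture* is

$$M=\sum_{j=1}^G\pi_jP_j,\qquad P_j=\mathrm{SM}(\mu_j,\Sigma_j,\nu_j),$$

with proportions $\pi_j\ge0$ summing to one. It clusters a point by maximum posterior probability.

Write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\|\cdot\|_1$ for the total variation norm. Put $\Sigma(w)=w^\top\Sigma w$. Observations are i.i.d. from a law $F$ with $\|F-M\|_1\le\eta$, for a given $\eta\in(0,1/2]$. This includes Huber contamination. The positive constants $C,c$ depend only on $G$ and may change from line to line.

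Only the product $V\Sigma$ matters, so errors are measured as follows.

**Definition 1.** Let $v_\varepsilon=\inf\{v:\nu((0,v])\ge\varepsilon\}$. A pair $(\hat\mu,\hat\Sigma)$ is an *$\varepsilon$-fit* of $\mathrm{SM}(\mu,\Sigma,\nu)$ if, for some $\kappa>0$,

$$\|\kappa\,\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F\le\varepsilon,\qquad |\Sigma^{-1/2}(\hat\mu-\mu)|\le\varepsilon\sqrt{v_\varepsilon}.$$

It is an *$\varepsilon$-fit on a subspace $W$* if this holds for the marginals on $W$.

The notion is affine invariant, and an $\varepsilon$-fit is an $\varepsilon'$-fit for $\varepsilon'\ge\varepsilon$.

### 3.2 The constrained parameter space

The running time, but not the error, depends on a bound $L\ge1$ for the number of digits of the parameters.

**A0** For all $j$, $|\mu_j|\le e^L$, and the eigenvalues of $v\Sigma_j$ lie in $[e^{-L},e^L]$ for all $v$ in the support of $\nu_j$.

**Remark 1.** A0 does not exclude heavy tails, because tails of probability $\eta$ can be counted as contamination. For a $t$ law with $f$ degrees of freedom, $\Pr(V>s)\le(e/s)^{f/2}$ and $\Pr(V<1/s)\le1/s$. It therefore suffices to increase $L$ by $1+(1+2/f)\log(1/\eta)$.

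We count real arithmetic operations, including elementary functions, eigendecompositions and random numbers. *Polynomial* means at most $(pL/\eta)^C$ observations and operations. Each step uses fresh observations. Its failure probability can be made inverse polynomially small by enlarging samples, or by repeating it and pooling the resulting lists. We do so without further mention. Where an algorithm tries several possibilities, runs that exceed their budget are abandoned.

### 3.3 Results used

**R1** (Arbas et al., 2023, Theorem 1.8). If $\Delta=|\Sigma^{-1/2}(\tilde\mu-\mu)|+\|\Sigma^{-1/2}\tilde\Sigma\Sigma^{-1/2}-I\|_F$, then
$$c\min(1,\Delta)\le\|N(\mu,\Sigma)-N(\tilde\mu,\tilde\Sigma)\|_1\le C\Delta .$$
In particular, an $\varepsilon$-fit satisfies
$$\|\mathrm{SM}(\mu,\Sigma,\nu)-\mathrm{SM}(\hat\mu,\kappa\hat\Sigma,\nu)\|_1\le C\varepsilon.\tag{1}$$

**R2** (Bakshi et al., 2022, Theorem 1.6 of the arXiv version). Fix $K$. Given $\delta$ and samples from a law within $\delta$ of a mixture of $K$ Gaussians, an algorithm returns at most $K$ weighted Gaussians. Its time is polynomial in $p$, $1/\delta$ and the bit size of the parameters. With high probability, all true components except a set of total weight $\delta'$ can be assigned to returned Gaussians within distance $\delta'$, and each returned weight is within $\delta'$ of the total weight assigned to it. Here $\delta'=C_K\delta^{c_K}$.

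**R3** (Diakonikolas, Tzamos and Kane, 2023, Theorem 1.5). For $n>D$ vectors $z_i$ in general position in $\mathbb R^D$, one can compute in time polynomial in $nD/\varepsilon$ an invertible $A$ such that the vectors $u_i=\sqrt D\,Az_i/|Az_i|$ satisfy $n^{-1}\sum_iu_iu_i^\top\preceq(1+\varepsilon)I$. This is the transform of Forster (2002).

**R4** (Diakonikolas et al., 2020, Theorem 1.2). Suppose a fraction $\alpha$ of $n\ge CN/\alpha$ points in $\mathbb R^N$ is drawn from a law with covariance at most $\sigma^2I$. In polynomial time one can compute $O(\alpha^{-2})$ vectors, one of which is, with high probability, within $O(\sigma\alpha^{-1/2}\log(1/\alpha))$ of the mean of that law.

We also use the Vapnik–Chervonenkis (VC) inequality and the Scheffé tournament (Devroye and Lugosi, 2001). From $N$ densities that can be evaluated and sampled, the tournament selects, in time polynomial in $N/\varepsilon$, one whose distance to $F$ is at most $C$ times the smallest distance plus $\varepsilon$.

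## 4 Reduction to Gaussian mixtures in high dimension

The lemmas of this section assume A0 and the following, for a large constant $C_0$.

**A1** $F$ has a density, all $\pi_j\ge\alpha$, $\|F-M\|_1\le\zeta$ and $p\ge1/\zeta$, where $\alpha\le1/C_0$ and $\zeta\le\alpha^{C_0}$.

Call a quantity *negligible* if it is at most $\zeta^c$, with $c$ not depending on $C_0$. Only finitely many such exponents occur. Choosing $C_0$ last, we can therefore absorb factors $C\alpha^{-C}$ into negligible quantities, and make these smaller than any required power of $\alpha$. Their bounds are known and serve as tuning constants.

**Remark 2.** A1 can always be arranged. Let $\zeta_0\ge\|F-M\|_1+1/p$ be small. Adding $N(0,\zeta_0e^{-L}p^{-1}I)$ noise gives $F$ a density and moves $M$ by at most $C\zeta_0$. Put $\alpha_s=\zeta_0^{(2C_0)^{-s}}$. One of the intervals $[\alpha_{s-1},\alpha_s)$, $1\le s\le G+1$, contains no proportion. Delete the components with proportion below $\alpha_{s-1}$ and renormalize. Then A1 holds with $\alpha=\alpha_s\le\zeta_0^c$ and $\zeta=\alpha^{C_0}$.

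### 4.1 Finding a common coordinate system

Splitting a mixture by quadratic features follows the partial clustering of Bakshi et al. (2022) and Diakonikolas, Kane, Lee et al. (2023). Here R3 replaces the covariance matrix, which may not exist.

**Lemma 1.** In polynomial time one can compute a list of pairs, each consisting of a region $R$ and an affine coordinate system, with the following property. For every $j$ there are a pair, an index set $J\ni j$ and a negligible $\xi$ such that:

(a) $P_i(R)\ge1-\xi$ for $i\in J$, and $P_i(R)\le\xi$ for $i\notin J$.

(b) For $i\in J$, in these coordinates and with the normalization $\operatorname{tr}\Sigma_i=p+1$,
$$\|\Sigma_i-I\|_F\le\xi\sqrt p,\qquad \Pr(|\mu_i|^2>p^{1/8}V_i)\le\xi .$$

*Proof.* Condition (a) holds for $R=\mathbb R^p$. Suppose it holds for some $R$, some $J\ni j$ and a negligible $\xi\ge\zeta$. We show that one round of computation gives either (b), or (a) for a smaller $J$, with a new negligible $\xi$.

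*Step A: isotropy.* Put $D=p+1$ and let $F_R$ be $F$ conditioned on $R$. Apply R3 to the vectors $(x,1)$ from a large sample of $F_R$. Then $u=\sqrt D\,A(x,1)/|A(x,1)|$ satisfies
$$\int uu^\top dF_R\preceq(1+\xi)I.\tag{2}$$
The passage from the sample to $F_R$ uses the VC inequality: the functions $\langle e,u\rangle^2$, $|e|=1$, are bounded by $D$, and their level sets are quadrics.

After a rotation, $A(x,1)=(\tilde x,a_0)$ with $a_0\ne0$ constant and $\tilde x$ an invertible affine function of $x$. Use $\tilde x$ as coordinates. Normalize $\operatorname{tr}\Sigma_i=D$, and put $S_i=\operatorname{diag}(\Sigma_i,0)$ and $m_i=(\mu_i,a_0)$. Under $P_i$,
$$u=\sqrt D\,Y/|Y|,\qquad Y=m_i/\sqrt V+(\Sigma_i^{1/2}Z,0).$$

For $i\in J$ let $P_i'=1_R\min(1,dF/dM)P_i$ and $\pi_i'=\pi_i/F(R)\ge\alpha$. Then $F_R\ge\sum_J\pi_i'P_i'$. The mass of $P_i'$ and the sum $\sum_J\pi_i'$ are both at least $1-2\xi/\alpha$. By (2) and Markov's inequality,
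$$P_i(\langle e,u\rangle^2\ge s)\le\frac2{\alpha s}+\frac{2\xi}\alpha\qquad(|e|=1,\ s>0).\tag{3}$$

*Step B: centers and eigenvalues.* Put $\varrho=\xi^{-1/16}\le p^{1/16}$. With probability at least $1/2-1/9$, the vector $(\Sigma_i^{1/2}Z,0)$ has length at most $3\sqrt D$ and a nonnegative inner product with $m_i$. If $|m_i|>\varrho\sqrt V$, this forces $\langle e,u\rangle^2\ge\varrho^2/16$ for $e=m_i/|m_i|$. By (3), $\Pr(|m_i|>\varrho\sqrt V)$ is negligible, which gives the second bound in (b).

Now let $e$ be a leading eigenvector of $S_i$. Given any $V$ with $|m_i|\le\varrho\sqrt V$, with probability at least $1/2-1/9$ we have $|Y|\le4\sqrt D$ and $|\langle e,Y\rangle|\ge\|S_i\|^{1/2}/2$. So (3) gives $\|S_i\|\le C/\alpha$, and hence $\|S_i\|_F^2\le CD/\alpha$.

*Step C: concentration of $uu^\top$.* Let $E_i$ be the event that $|m_i|\le\varrho\sqrt V$ and $|Y|^2\ge D/2$. By Step B and Chebyshev's inequality, its complement has negligible probability. For symmetric $H$ put $H_0=H-D^{-1}\langle H,S_i\rangle I$. Then
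$$\langle H,uu^\top-S_i\rangle=\frac D{|Y|^2}\,Y^\top H_0Y,\qquad\langle H_0,S_i\rangle=0,\qquad\|H_0\|_F\le C\alpha^{-1/2}\|H\|_F .$$
Given $V$ with $|m_i|\le\varrho\sqrt V$, the $L^2$ norm of $Y^\top H_0Y$ is at most $\|H_0\|_F(\varrho^2+2\varrho\|S_i\|^{1/2}+\sqrt2\|S_i\|)$. Hence, with $\beta=C\varrho^2\alpha^{-2}$,
$$\mathbb E\big[\langle H,uu^\top-S_i\rangle^2;E_i\big]\le\beta^2\|H\|_F^2.\tag{4}$$
Let $P_i''(dx)=\Pr(E_i\mid X=x)P_i'(dx)$. Its mass is one up to a negligible error, and (4) also bounds the integral against $P_i''$.

*Step D: stop or split.* Put $\Gamma=\xi^{-1/4}$, so that $\beta/\Gamma$ and $\Gamma/\sqrt D$ are negligible.

Suppose first that $\|S_i-S_l\|_F\le\Gamma$ for all $i,l\in J$. By (2) and (4), for each $l\in J$,
$$\sigma S_l\preceq(1+\xi)I+K,\qquad\|K\|_F\le2\Gamma,$$
where $\sigma=\sum_J\pi_i'P_i''(\mathbb R^p)$ and $1-\sigma$ is negligible. Taking the inner product with $S_l$ gives $\sigma\|S_l\|_F^2\le(1+\xi)D+C\Gamma\sqrt{D/\alpha}$. Since $\|S_l-I\|_F^2=\|S_l\|_F^2-D$, (b) follows.

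Otherwise $\|S_i-S_l\|_F>\Gamma$ for some $i,l\in J$. By (4), R4 applied to the matrices $uu^\top$ gives a list containing $\hat S_i,\hat S_l$ within $C\beta/\alpha\le\Gamma/10$ of $S_i,S_l$. For $H=(\hat S_i-\hat S_l)/\|\hat S_i-\hat S_l\|_F$ we have $\langle H,S_i-S_l\rangle\ge3\Gamma/5$. Thus some integer $s\in[-D,D]$ between $\langle H,S_l\rangle$ and $\langle H,S_i\rangle$ is at distance at least $\Gamma/(4G)$ from every $\langle H,S_k\rangle$, $k\in J$. By (4), each component in $J$ lies on one side of $\{u^\top Hu=s\}$, up to negligible probability. Intersecting $R$ with the side of $j$ gives (a) for a smaller $J$.

The algorithm records the current pair and follows all choices of $\hat S_i,\hat S_l$, $s$ and side, to depth $G$. ∎

### 4.2 Trimming to a shell

Take a pair from Lemma 1, enlarge $\xi$ so that $\xi\ge p^{-3/16}$, and put $h=\xi^{1/8}$. Define $\ell(x)=\sqrt p\log(|x|^2/p)$. Let $\gamma_h$ be $N(0,I)$ conditioned on $0\le\ell<h$, and let $U(\mu,\Sigma)$ be the law of $\mu+\Sigma^{1/2}Z$ for $Z\sim\gamma_h$. For integer $n$ put
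$$T_n=R\cap\{nh\le\ell<(n+1)h\},\qquad r_n^2=e^{nh/\sqrt p}.$$

**Lemma 2.** For some shell $T=T_n$ the following holds after dividing the coordinates by $r_n$, keeping $\operatorname{tr}\Sigma_i=p+1$. There are a number $q\ge c\alpha^2h/(L\sqrt p)$, probabilities $\bar\pi_i$ supported on $J$, and a negligible $\xi_*\ge h$ such that
$$\|(F-M)|_T\|_1+\sum_i\|\pi_iP_i|_T-q\bar\pi_iU(\mu_i,\Sigma_i)\|_1\le\xi_*q.\tag{5}$$
Moreover $\bar\pi_j\ge\alpha^2/6$, the $\alpha$-quantile of $V_j$ is at least $1/2$, and $|\mu_i|^2\le2p^{1/8}$ whenever $\bar\pi_i>0$.

*Proof.* Let $i\in J$ and $X=\mu_i+\sqrt V\Sigma_i^{1/2}Z$. Note that $\|\Sigma_i\|\le2\sqrt p$. Given $V$ with $|\mu_i|^2\le p^{1/8}V$, the variable
$$|X|^2/V-|Z|^2=|\mu_i|^2/V+2V^{-1/2}\mu_i^\top\Sigma_i^{1/2}Z+Z^\top(\Sigma_i-I)Z$$
has $L^2$ norm at most $C(p^{5/16}+\xi\sqrt p)\le C\xi\sqrt p$. Hence $\ell(X)$ differs from $\ell_i=\ell(\sqrt VZ)=\sqrt p\log V+\ell(Z)$ by at most $\sqrt\xi$, except with probability $C\xi$.

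The density of $\ell(Z)$ is proportional to $\exp(\sqrt p\,s/2-pe^{s/\sqrt p}/2)$. It is unimodal, its maximum at $0$ is of order one, and its logarithmic derivative is $O(h)$ on $[0,h]$. The density of $\ell_i$ is an average of translates of it, so it has total variation at most $C$.

It follows that $\ell(X)$ and $\ell_i$ fall in different cells of the grid $h\mathbb Z$ with probability at most $C\sqrt\xi/h$. Replacing the density of $\ell_i$ in each cell by a multiple of the translated law of $\ell$ under $\gamma_h$ costs at most $Ch$. The direction of $Z$ is uniform and independent of $\ell_i$. So, with $q_{i,n}=\Pr(nh\le\ell_i<(n+1)h)$,
$$\sum_n\|P_i|_{T_n}-q_{i,n}U(\mu_i,r_n^2\Sigma_i)\|_1\le Ch.$$
Set $q_{i,n}=0$ for $i\notin J$. Also reset $q_{i,n}$ to zero unless $r_n^2$ is within a factor two of some $v$ in the support of $\nu_i$ with $|\mu_i|^2\le p^{1/8}v$. This removes mass at most $C\xi$.

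Put $q_n=\sum_i\pi_iq_{i,n}$, and let $e_n$ be the left side of (5) for $T_n$, with $q\bar\pi_i=\pi_iq_{i,n}$. Then $\sum_ne_n\le C_1h$. Consider the $n$ with $q_{j,n}>0$ for which $r_n^2$ is at most twice the $\alpha$-quantile of $V_j$. By A0 there are at most $N_0=CL\sqrt p/h$ of them, and over them $\sum\pi_jq_{j,n}\ge\alpha^2/2$. One of them therefore satisfies
$$\pi_jq_{j,n}\ge\frac{\alpha^2}6\Big(q_n+\frac{e_n}{C_1h}+\frac1{N_0}\Big).$$
This $n$ has all the stated properties. ∎

### 4.3 Gaussian data from pairs

The laws $U(\mu,\Sigma)$ are not Gaussian, because their radius is nearly fixed. The inner product of two observations still fluctuates, and its law is nearly the same for all pairs of clusters. A single rejection rule can therefore restore the missing variation for all clusters at once.

Fix constants $a,b>0$ with $a^2+b^2=1$. For $t\ge1$ put
$$\psi(\tau)=\min\big\{1,\exp\big((1-2a^2b^2)(\tau^2-t^2)/2\big)\big\},\qquad\bar\psi=\int\psi\,dN(0,1)\ge e^{-t^2/2}.$$

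**Lemma 3.** Let $X_k\sim U(\mu_k,\Sigma_k)$, $k=1,2$, be independent, with $\|\Sigma_k-I\|_F\le\xi\sqrt p$ and $|\mu_k|^2\le2p^{1/8}$. Accept the pair with probability $\psi(\langle X_1,X_2\rangle/\sqrt p)$. The subprobability law of $aX_1+bX_2$ on acceptance is within $Cth+C\bar\psi e^{-a^2b^2t^2}$ of
$$\bar\psi\,N(a\mu_1+b\mu_2,\ a^2\Sigma_1+b^2\Sigma_2).$$

*Proof. Step A: simplify the rule.* Write $X_k=\mu_k+\Sigma_k^{1/2}Z_k$ and $K_k=\Sigma_k^{1/2}-I$. Both $|\sqrt\lambda-1|$ and $(\sqrt\lambda-1)^2$ are at most $|\lambda-1|$. So $\|K_k\|_F$ and $\|K_k^2\|_F$ are at most $\xi\sqrt p$, and $\|K_1K_2\|_F^2=\langle K_1^2,K_2^2\rangle\le\xi^2p$.

Therefore $\langle X_1,X_2\rangle-\langle Z_1,Z_2\rangle$ has $L^2$ norm at most $C\xi\sqrt p$. As $\psi$ is $t$-Lipschitz, we may accept with probability $\psi(\tau)$, where $\tau=\langle Z_1,Z_2\rangle/\sqrt p$, at cost $Ct\xi$. The means now act only as a translation, so take them to be zero. On acceptance, $z=(Z_1,Z_2)$ has density $\Omega/q_0^2$ with respect to $N(0,I_{2p})$, where $q_0\ge ch$ and
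$$\Omega(z)=1\{0\le\ell(Z_1)<h\}\,1\{0\le\ell(Z_2)<h\}\,\psi(\tau).$$

*Step B: reduce to identity shapes.* The output is $Bz$ with $B=[a\Sigma_1^{1/2},\,b\Sigma_2^{1/2}]$. Put $B_0=[aI,\,bI]$ and write $B=(BB^\top)^{1/2}B_1$. The polar factor $B_1$ is a nearest matrix to $B$ with orthonormal rows, so $\|B_1-B_0\|_F\le2\xi\sqrt p$.

Complete $B_0$ to an orthogonal matrix by the rows $[-bI,\,aI]$. Complete $B_1$ by projecting these rows onto the orthogonal complement of its row space and taking a polar factor there. Each of these two operations moves them by at most $\|B_1-B_0\|_F$. Hence $B_1=B_0O$ for an orthogonal $O$ with $\|O-I\|_F\le C\xi\sqrt p$.

The function $\Omega$ depends on three quadratic forms $z^\top Hz$ with $\|H\|\le1$. For each, $O^\top HO-H$ has trace zero and Frobenius norm at most $C\xi\sqrt p$. Under $N(0,I_{2p})$, replacing $z$ by $Oz$ thus changes each form by at most $C\xi\sqrt p$ in $L^2$. Chebyshev's inequality and the bounded density of $\ell(Z_k)$ give $\mathbb E|\Omega(Oz)-\Omega(z)|\le Ct\sqrt\xi$. After division by $q_0^2$ this is at most $Cth$.

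We may therefore use the weight $\Omega(Oz)$. Substituting $Oz$ for $z$ turns the output into $(BB^\top)^{1/2}B_0z$, with weight $\Omega(z)$. Since $BB^\top=a^2\Sigma_1+b^2\Sigma_2$, it remains to treat $\Xi=aZ_1+bZ_2$.

*Step C: identity shapes.* The weighted law of $\Xi$ is spherical, so it suffices to compare radial laws. We have
$$(|\Xi|^2-p)/\sqrt p=2ab\,\tau+O(h),$$
where the last term depends only on $|Z_1|$ and $|Z_2|$. Given these norms, $\tau$ is $\sqrt p\,(1+O(h/\sqrt p))$ times a coordinate of a uniform unit vector. Its law is thus within $Ch$ of $N(0,1)$ (Diaconis and Freedman, 1987).

Weighting $N(0,1)$ by $\psi/\bar\psi$ gives a density that is a multiple of $e^{-a^2b^2\tau^2}$ on $[-t,t]$ and is below that multiple outside. Under it, $2ab\tau$ is within $Ce^{-a^2b^2t^2}$ of $N(0,2)$. Finally, $(\chi_p^2-p)/\sqrt p$ is within $C/\sqrt p\le Ch$ of $N(0,2)$. ∎

Choose $t$ with $e^{-t^2}=\xi_*$, and draw pairs from $F$ conditioned on $T$. By Lemmas 2 and 3, an accepted $aX_1+bX_2$ has a law within negligible distance of the Gaussian mixture
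$$\sum_{i,l}\bar\pi_i\bar\pi_l\,N(a\mu_i+b\mu_l,\ a^2\Sigma_i+b^2\Sigma_l).\tag{6}$$

**Proposition 1.** Assume A0 and put $\varepsilon=C(\eta+1/p)^c$. In polynomial time one can compute a list containing an $\varepsilon$-fit of every component with $\pi_j\ge\varepsilon$.

*Proof.* Try each $\alpha$ of Remark 2, each pair of Lemma 1, and each shell containing one of polynomially many observations. By the lower bound on $q$, this includes the shell of Lemma 2. Take $a=b=2^{-1/2}$ and apply R2, with $K=G^2$, to the accepted combinations.

In the original coordinates, the components of (6) satisfy A0 with $L+1$, by the resetting of $q_{i,n}$ in Lemma 2. So $O(L+\log p)$ bits per parameter suffice. The component $N((a+b)\mu_j,\Sigma_j)$ has weight at least $\alpha^4/36$, so it is recovered up to negligible distance. Divide the returned mean by $a+b$. By R1 and the quantile bound in Lemma 2, the result is an $\alpha$-fit of $P_j$. ∎

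## 5 Stability of centers and shapes

A0 is not assumed in this section. Clipping each $V_j$ to a large compact interval changes the mixtures arbitrarily little and preserves the quantiles involved, so we may assume compact supports. The next proof eliminates components by differential operators, an idea that Liu and Moitra (2021) apply to generating functions of Gaussian mixtures.

**Lemma 4.** Let $W$ have dimension $m\le G^2+2$, and let $p>2G(m+1)$. Let $M,M'$ be $G$-mixtures with $\|M-M'\|_1\le\delta$, and put $\varepsilon=C\delta^c$. Every component of $M$ with proportion at least $\varepsilon$ has an $\varepsilon$-fit on $W$ among the centers and shapes of $M'$.

*Proof.* Suppose that $\pi_1\ge\varepsilon$ and that no such fit exists, for some $\varepsilon\le1$. We show that $\varepsilon^C\le C\delta$. Normalize $\mu_1=0$, $\Sigma_1=I$ and $v_\varepsilon=1$. The index $i$ ranges over the components of both mixtures.

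*Step A: reduction to the plane.* Choose a unit vector $e$ orthogonal to all $\mu_i$ and all $\Sigma_iW$. This imposes at most $2G(m+1)$ linear conditions. Normalize $\Sigma_i(e)=1$.

For each component of $M'$, the quartic $(\Sigma_i(w)-|w|^2)^2+|w|^2\langle w,\mu_i\rangle^2$ has supremum at least $c\varepsilon^2$ on the unit sphere of $W$. For forms of bounded degree and dimension, compactness shows that the supremum of a product is at least $c$ times the product of the suprema. At a maximizer $w$ of the product, all components of $M'$ therefore satisfy
$$\Delta_i:=|s_i-1|+|m_i|\ge c\varepsilon,\qquad s_i=\Sigma_i(w),\quad m_i=\langle w,\mu_i\rangle .$$
Pass to the marginal of $(y,z)=(\langle w,X\rangle,\langle e,X\rangle)$, and put $t=z^2$ and $\lambda_i=1/(2V_i)$. Up to a common constant, component $i$ has density
$$g_i(Q_i)=s_i^{-1/2}\,\mathbb E\big[\lambda_ie^{-\lambda_iQ_i}\big],\qquad Q_i=(y-m_i)^2/s_i+t .$$

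*Step B: choice of scale.* For $r=1,\frac12,\frac14,\dots$, let $\delta_r$ be the $L^1$ distance of the two marginal densities on the box $\{|y|<r,\ r<z<2r\}$. Put
$$a_r=\pi_1\Pr(r^2/4<V_1\le r^2),\qquad b_r=\sum_{i\text{ in }M}\pi_i\,\mathbb E\big[r^2\lambda_i(1+r^2\lambda_i)e^{-r^2\lambda_i}\big].$$
Then $\sum a_r\ge\varepsilon^2$, $\sum\delta_r\le\delta$ and $\sum b_r\le C$. So some $r$ satisfies $\delta_r/\delta+b_r\le C\varepsilon^{-2}a_r$, with $a_r>0$. Rescale so that $r=1$. This can only increase the $\Delta_i$.

*Step C: elimination.* Suppose that $0<\rho'<\rho\le1/2$ and that every component is either *near*, with $\Delta_i<\rho'$, or *far*, with $\Delta_i\ge\rho$. Suppose also that all components of $M'$ are far. We claim that
$$\rho^{C_1}\le C_2\,\varepsilon^{-2}(\delta+\rho').\tag{7}$$

On the box, $Q_i\ge1$. Replacing $Q_i$ by $Q_1=y^2+t$ and $s_i$ by $1$ in all near components thus changes the density there by at most $C\rho'b_1$. The near components then sum to $\int e^{-\lambda Q_1}\vartheta(d\lambda)$, where $\vartheta$ is a positive measure with $\vartheta([1/2,2])\ge a_1/2$.

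For a far component define
$$\mathcal D_i=\frac{s_i\,\partial_y-2(y-m_i)\,\partial_t}{1+\Delta_i}.$$
Its coefficients are bounded on the box, $\mathcal D_iQ_i=0$, and every $\mathcal D_iQ_l$ is an affine function of $y$ alone. Consider finite sums of terms $y^ng_l^{(k)}(Q_l)$. On such sums $\mathcal D_i$ raises the largest $n$ by at most one, and $\mathcal D_l$ lowers it. List the far components as $i_1,\dots,i_K$. By induction,
$$\mathcal D=\mathcal D_{i_K}^{2^{K-1}}\cdots\mathcal D_{i_2}^2\,\mathcal D_{i_1}$$
annihilates all of them.

For a polynomial $f(y)$,
$$\mathcal D_i\big(fe^{-\lambda Q_1}\big)=(\tau_if'+\lambda k_if)\,e^{-\lambda Q_1},\qquad\tau_i=\frac{s_i}{1+\Delta_i},\quad k_i(y)=\frac{2((1-s_i)y-m_i)}{1+\Delta_i}.$$
Here $0\le\tau_i\le1$, and the absolute coefficients of $k_i$ sum to a number in $[\rho,2]$. Thus $\mathcal De^{-\lambda Q_1}=\Pi(y,\lambda)e^{-\lambda Q_1}$ for a polynomial $\Pi$ with bounded degree and coefficients.

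Comparing degrees shows that $f\mapsto\tau f'+\lambda kf$ is injective when $\lambda k\ne0$. Regard $\int_{-1/2}^{1/2}\Pi^2dy$ as a polynomial in $\lambda$ and all $\tau_i,k_i$, on the compact set $\lambda\in[1/2,2]$, $\tau_i\in[0,1]$, $\|k_i\|\le2$. It vanishes only where $\prod_i\|k_i\|$ does. The Łojasiewicz inequality (Bochnak et al., 1998, Corollary 2.6.7) gives
$$\int_{-1/2}^{1/2}\Pi(y,\lambda)^2dy\ge c\rho^{C_1}\qquad(1/2\le\lambda\le2).$$

The operator $\tilde{\mathcal D}=\Pi(y,-\partial_t)\,\mathcal D$ annihilates the far components. It maps the near ones to $\int\Pi^2e^{-\lambda Q_1}\vartheta(d\lambda)\ge0$. Apply it to the difference of the two densities, after the above replacement. Integrate against a fixed smooth $\varphi\ge0$ that is supported in $\{|y|<1,\ 1<t<4\}$ and equals one on $[-1/2,1/2]\times[2,3]$. The result is at least $c\rho^{C_1}a_1$. Integration by parts bounds it by $C(\delta_1+\rho'b_1)$. With Step B this proves (7).

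*Step D.* Put $\rho_0=c\varepsilon$ and $\rho_{s+1}=\varepsilon^2\rho_s^{C_1}/(2C_2)$. As $\Delta_1=0$, one of the intervals $[\rho_{s+1},\rho_s)$ with $s<G$ contains no $\Delta_i$. For this $s$, (7) gives $\rho_s^{C_1}\le2C_2\delta/\varepsilon^2$. Hence $\varepsilon^C\le C\delta$. ∎

**Theorem 1 (Dimension-free stability).** Let $p>2G(2G+1)$, let $M,M'$ be arbitrary $G$-mixtures with $\|M-M'\|_1\le\delta$, and put $\varepsilon=C\delta^c$. Every component of $M$ with proportion at least $\varepsilon$ has an $\varepsilon$-fit among the centers and shapes of $M'$.

*Proof.* We prove this once with $\varepsilon=C\sqrt p\,\delta^{c_1}$ and once with $\varepsilon=C(\delta+1/p)^c$. The theorem follows by using the first bound when $p\le\delta^{-c_1}$ and the second otherwise.

Let $\varepsilon_0=C\delta^{c_1}$ be the bound of Lemma 4. Suppose a pair is not a $C\sqrt p\,\varepsilon_0$-fit of $P_j$, and standardize $\Sigma_j=I$. Then the pair fails to be an $\varepsilon_0$-fit on every subspace containing certain two vectors. These are its extreme eigenvectors if the shape is at fault, and otherwise the difference of the centers suffices. If this happened for all components of $M'$, the span of these at most $2G$ vectors would contradict Lemma 4. This proves the first bound.

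For the second, apply Remark 2 to $\bar M=(M+M')/2$, deleting the light components from both $M$ and $M'$. Apply Lemmas 1 and 2 to the $2G$-mixture $\bar M$, with $F=M'$ and with $j$ a component of $M$. By (5), $M|_T$ and $M'|_T$ agree up to a negligible multiple of $q$. Up to the same error, each equals $2q\sum\bar\pi_iU(\mu_i,\Sigma_i)$, summed over its own components.

By Lemma 3, the normalized mixtures (6) formed from $M$ and from $M'$ are at negligible distance. Run R2 on samples from the first. With positive probability its conclusion holds for both. Hence $N((a+b)\mu_j,\Sigma_j)$ is at negligible distance from $N(a\mu_i+b\mu_l,a^2\Sigma_i+b^2\Sigma_l)$, for some components $i,l$ of $M'$.

Do this for $G^2+1$ fixed distinct pairs $(a,b)$. Two of them give the same $(i,l)$. For both, R1 shows that
$$a(\mu_i-\mu_j)+b(\mu_l-\mu_j)\qquad\text{and}\qquad a^2(\Sigma_i-\Sigma_j)+b^2(\Sigma_l-\Sigma_j)$$
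are negligible in the norms standardized by $\Sigma_j$. Solving these two invertible linear systems shows that $\mu_i-\mu_j$ and $\Sigma_i-\Sigma_j$ are negligible in the same norms. By the quantile bound in Lemma 2, $(\mu_i,\Sigma_i)$ is an $\alpha$-fit of $P_j$. ∎

## 6 Algorithms

A0 is assumed throughout this section.

### 6.1 From a list to a fitted mixture

Given centers and shapes, what remains is a convex problem. Its robustness follows from a convexity argument familiar from van de Geer (2000).

**Lemma 5.** Let $\|F-M\|_1\le\varepsilon\le1/2$. Suppose a list of $N$ pairs contains an $\varepsilon$-fit of every component with $\pi_j\ge\varepsilon$. In time $(NpL/\varepsilon)^C$ one can compute a $G$-mixture $\hat M$ with $\|\hat M-M\|_1\le C\sqrt\varepsilon$.

*Proof.* Normalize the listed shapes to have operator norm one. Take a geometric grid of scales in $[e^{-L}/2,\,2e^L]$ with ratio $1+\varepsilon/\sqrt p$. For each $G$-tuple from the list, consider the convex hull of the $n_0\le CL\sqrt p/\varepsilon$ Gaussians with these centers, shapes and scales. Its members are $G$-mixtures. By (1) and R1, one hull contains a density $f$ within $C\varepsilon$ of $M$.

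In each hull, compute $\hat f$ whose average log-likelihood on $x_1,\dots,x_n$ is within $\varepsilon$ of the maximum. The EM algorithm for the weights, started from equal weights, does this in $O(\varepsilon^{-1}\log n_0)$ steps. Indeed, for optimal weights $w^*$, Jensen's inequality bounds the gap at step $s$ by $\sum_kw_k^*\log(w_k^{(s+1)}/w_k^{(s)})$, which telescopes (Csiszár and Tusnády, 1984).

In the hull containing $f$, compare $\hat f$ with $(\hat f+f)/2$ and use $\log u\le u-1$. This gives
$$\frac1n\sum_{i=1}^n\frac{2\hat f}{\hat f+f}(x_i)\ge1-\varepsilon .$$
The summand lies in $[0,2]$, and its superlevel sets belong to a class of VC dimension at most $n_0$. For polynomial $n$, the average can therefore be replaced by the integral against $F$, and then against $f$, at cost $C\varepsilon$. Thus
$$1-C\varepsilon\le\int\frac{2\hat ff}{\hat f+f}=1-\frac12\int\frac{(\hat f-f)^2}{\hat f+f}\le1-\frac14\|\hat f-f\|_1^2 .$$
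A Scheffé tournament among the $N^G$ fits completes the proof. ∎

### 6.2 Bounded dimension

Put $p_0=2G(G^2+3)$. We build candidates from a few observations, as in the compression schemes of Ashtiani et al. (2020).

**Lemma 6.** If $p\le p_0+1$, a $G$-mixture within $C\eta^{1/4}$ of $M$ can be computed in polynomial time.

*Proof.* Put $\varepsilon=3\sqrt\eta$ and let $\pi_j\ge\varepsilon$. The part of $\pi_jP_j$ generated with $V\le v_\varepsilon$ has mass at least $9\eta$. Thinning it by $\min(1,dF/dM)$ removes mass at most $\eta$ and leaves a measure dominated by $F$. Split the range of $V$ into $O(L)$ intervals $[v,2v)$ with $v\le v_\varepsilon$. Some interval has mass at least $c\eta/L$ and keeps at least half of it.

A sample of size $CL/\eta$ therefore contains, with high probability, $p+1$ points from this thinned part. After normalization, their joint density is at most $2^{p+1}$ times the unthinned one. So with probability at least $0.9$, after standardizing by $\mu_j$ and $v\Sigma_j$, they have length at most $C$ and span a simplex of volume at least $c$.

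In the affine coordinates that send these points to $0,e_1,\dots,e_p$, we have $|\mu_j|\le C$ and $cI\preceq v\Sigma_j\preceq CI$. A grid of mesh $c\varepsilon$ on this set contains an $\varepsilon$-fit. Pool these grids over all $(p+1)$-tuples of observations and apply Lemma 5. ∎

### 6.3 Moderate dimension

Here we can afford to lose powers of $p$. We assemble the parameters from low-dimensional marginals, as Moitra and Valiant (2010) and Belkin and Sinha (2010) do for Gaussians.

**Lemma 7.** Let $p>p_0$ and $\varepsilon'=Cp^2\eta^c$. In polynomial time one can compute a list containing an $\varepsilon'$-fit of every component with $\pi_j\ge\varepsilon'$.

*Proof.* We may assume $\varepsilon'\le1$. For shapes on a subspace $W$, define the pseudometric
$$d_W(\Sigma,\tilde\Sigma)=\log\max_{w,w'\in W\setminus\{0\}}\frac{\Sigma(w)\,\tilde\Sigma(w')}{\tilde\Sigma(w)\,\Sigma(w')}.$$
It increases with $W$.

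*Step A: queries.* Given $W$ of dimension at most $G^2+2$, project the data orthogonally onto a subspace of dimension $p_0+1$ containing $W$, and apply Lemma 6. Delete the fitted components whose proportion is below the threshold of Lemma 4. Return the remaining centers and shapes, restricted to $W$.

Apply Lemma 4 from the unpruned fit to the projection of $M$, and from that projection to the renormalized pruned fit. For some $\varepsilon=C\eta^c$, the at most $G$ returned pairs then satisfy:

(i) Every component with $\pi_j\ge\varepsilon$ has an $\varepsilon$-fit on $W$ among them, whose shape is within $\varepsilon$ of $\Sigma_j$ in $d_W$.

(ii) Every returned shape is within $\varepsilon$ of some $\Sigma_i$ in $d_W$.

*Step B: following one cluster.* Start with the base $W_0=\operatorname{span}(e_1)$. For each shape $\Lambda$ returned for $W_0$, run Steps B and C. To evaluate the shape at a vector $w$, query $W=W_0+\operatorname{span}(w)$. Call a returned shape *compatible* if it is within $2\varepsilon$ of $\Lambda$ in $d_{W_0}$.

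If two compatible shapes are more than $8\varepsilon$ apart in $d_W$, restart the whole procedure with base $W$. By (ii), two true shapes are then at most $6\varepsilon$ apart on the old base and more than $6\varepsilon$ apart on the new one. This happens at most once for each pair of components. So there are at most $\binom G2$ restarts, and all queries have dimension at most $G^2+2$.

Otherwise use any compatible shape, abandoning $\Lambda$ if there is none. Suppose $\pi_j\ge\varepsilon$ and $\Lambda$ is the shape given by (i) for $j$. Then the fit of $j$ on $W$ is compatible, so the shape used is within $9\varepsilon$ of $\Sigma_j$. With the normalization $\Sigma_j(e_1)=1$, we obtain $\Sigma_j(w)$ up to a factor $e^{\pm9\varepsilon}$.

*Step C: shapes.* Maintain a matrix $A$ with $K=A^\top\Sigma_jA\preceq I$. Start from $A=e^{-L}I$, for which $\lambda_{\min}(K)\ge e^{-4L}$. Polarization and Step B give a symmetric $\hat K$ with $\|\hat K-K\|\le\varepsilon_1=Cp\varepsilon\le1/6$. Replace $A$ by $A(\hat K+2\varepsilon_1I)^{-1/2}$. Since $K\preceq\hat K+2\varepsilon_1I\preceq K+3\varepsilon_1I$, we still have $K\preceq I$, and
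$$1/\lambda_{\min}(K_{\rm new})\le1+3\varepsilon_1/\lambda_{\min}(K).$$
After $O(L+\log(1/\varepsilon))$ rounds, $1/\lambda_{\min}(K)\le1+7\varepsilon_1$. Then $(AA^\top)^{-1}$ has relative Frobenius error at most $Cp^{3/2}\varepsilon$.

*Step D: centers.* We use the random-line device of local list decoding (Sudan et al., 2001). Work in the coordinates $A^\top x$, where $I/3\preceq\Sigma_j\preceq I$, and put $r=\sqrt{v_\varepsilon}$. Draw $g\sim N(0,I)$ and query its span. One returned center has a value $\gamma$ at $g$ with $|\gamma-\langle g,\mu_j\rangle|\le\varepsilon r|g|$. Try each of the returned values.

For each $k$, query the span of $e_k$ and $g^{(k)}=g-g_ke_k$. Select the returned center whose value at $g$ is closest to $\gamma$, and record its value at $e_k$. By (i), its error at $g$ is at most $3\varepsilon r|g|$.

The errors $\Delta_1,\Delta_2$ of any returned center at $g^{(k)}$ and $e_k$ are independent of $g_k$, and its error at $g$ is $\Delta_1+g_k\Delta_2$. Hence, with probability at least $0.9$, we have $|g|\le5\sqrt p$ and
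$$|\Delta_1+g_k\Delta_2|\ge|\Delta_2|/(20Gp)$$
for all $k$ and all returned centers. Each recorded coordinate then has error at most $Cp^{3/2}\varepsilon r$. Together with Step C, this gives a $Cp^2\varepsilon$-fit. ∎

### 6.4 The estimator

**Theorem 2 (Polynomial-time robust estimation).** For every $G$ there are constants $C,c>0$ and an algorithm with the following property. Let $M$ be any $G$-mixture on $\mathbb R^p$ satisfying A0, and let $\|F-M\|_1\le\eta$. Given $\eta$, $L$ and i.i.d. observations from $F$, the algorithm uses at most $(pL/\eta)^C$ observations and operations. With probability at least $0.9$, it returns a $G$-mixture $\hat M$ such that
$$\|\hat M-M\|_1\le C\eta^c .$$

*Proof.* We may assume that $\eta$ is small. For $p\le p_0$, use Lemma 6. Otherwise let $c_1$ be the exponent in Lemma 7. Use Lemma 7 if $p\le\eta^{-c_1/4}$, and Proposition 1 if not. In both cases we obtain a polynomial list containing a $C\eta^c$-fit of every component with proportion at least $C\eta^c$. Lemma 5 finishes the proof. ∎

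## 7 Robustness, consistency and clustering

In this section $p>2G(2G+1)$, and we work on the event that Theorem 2 succeeds. By Remark 1, the results also apply to untruncated heavy tails. Theorem 1, applied in both directions, gives a bound on the bias under contamination that does not depend on the dimension.

**Corollary 1.** Put $\varepsilon=C\eta^c$. Every component of $M$ with proportion at least $\varepsilon$ has an $\varepsilon$-fit among the centers and shapes of $\hat M$, and the same holds with $M$ and $\hat M$ exchanged.

Without contamination, take $\eta$ as small as $n$ observations allow. Under A0 all these errors are then at most $C(pL\,n^{-c})^c$. The estimator is thus consistent for the generating centers and shapes, at a polynomial rate.

Classifying individual points correctly requires some separation.

**A2** There are sets $R_1,\dots,R_G$ with $P_j(R_j)\ge1-\omega$, to each of which $N(\mu_i,v\Sigma_i)$ gives mass at most $\omega$, for all $i\ne j$ and $v>0$.

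For example, suppose that for every $i\ne j$ some direction $e$ satisfies
$$P_j\big(|\langle e,X-\mu_j\rangle|\ge\omega|\langle e,\mu_i-\mu_j\rangle|\big)\le\omega .$$
Intersecting the corresponding slabs gives A2 with $C\omega$ in place of $\omega$. This covers the second example of Section 2.

**Corollary 2.** Assume A2 and that all $\pi_j>C(\omega+\eta^c)$. After relabelling,
$$\sum_j\|\hat\pi_j\hat P_j-\pi_jP_j\|_1\le C(\omega+\eta^c).$$
The maximum posterior rule of $\hat M$ misclassifies a draw from $M$ with probability at most $C(\omega+\eta^c)$.

*Proof.* Put $\varepsilon=\omega+\eta^c$. By Corollary 1 and (1), each fitted component $l$ with proportion at least $C\varepsilon$ is within $C\varepsilon$ of a scale mixture with the center and shape of some true component $\sigma(l)$. It therefore gives mass at most $C\varepsilon$ to $R_j$ for $j\ne\sigma(l)$. Since $\hat M(R_j)\ge\pi_j-C\varepsilon$, every $j$ is a value of $\sigma$. So $\sigma$ is a bijection, and we relabel it as the identity.

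On $R_j$, the measures $\hat\pi_j\hat P_j$ and $\pi_jP_j$ now differ by at most $C\varepsilon$. Hence $\hat\pi_j\ge\pi_j-C\varepsilon$ for all $j$, and summation gives $|\hat\pi_j-\pi_j|\le C\varepsilon$. Both measures thus have mass at most $C\varepsilon$ outside $R_j$, which proves the first claim.

The two joint laws of label and observation are therefore within $C\varepsilon$ of each other. So the Bayes rule of $\hat M$ has risk under $M$ within $C\varepsilon$ of the Bayes risk, which A2 bounds by $G\omega$. ∎

## 8 Concluding remarks

For a fixed number of clusters, unknown heavy tails are no obstacle to robust estimation in polynomial time. The estimator needs no noise density and no eigenvalue ratio, and its target is the generating mixture itself.

The result concerns what is computable in principle, and the algorithm is not a practical substitute for the RIMLE. We have not tracked the constants. The bounds are informative only for contamination below a small constant depending on $G$. The exponent of $p$ must grow with $G$ for statistical query algorithms, already for Gaussians (Diakonikolas et al., 2017). We have not treated skewed clusters, elliptical laws that are not scale mixtures, or misclassification rates for strongly overlapping clusters. Finally, Lemmas 1–3 do not depend on which Gaussian method is applied afterwards, so they may also be useful with faster ones.

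## References

Arbas, J., H. Ashtiani and C. Liaw (2023). Polynomial time and private learning of unbounded Gaussian mixture models. arXiv:2303.04288.

Ashtiani, H., S. Ben-David, N. Harvey, C. Liaw, A. Mehrabian and Y. Plan (2020). Near-optimal sample complexity bounds for robust learning of Gaussian mixtures via compression schemes. *J. ACM* 67.

Bakshi, A., I. Diakonikolas, H. Jia, D. Kane, P. Kothari and S. Vempala (2022). Robustly learning mixtures of $k$ arbitrary Gaussians. *STOC*. arXiv:2012.02119.

Banfield, J. and A. Raftery (1993). Model-based Gaussian and non-Gaussian clustering. *Biometrics* 49.

Belkin, M. and K. Sinha (2010). Polynomial learning of distribution families. *FOCS*.

Bochnak, J., M. Coste and M.-F. Roy (1998). *Real Algebraic Geometry*. Springer.

Chaudhuri, K. and S. Rao (2008). Beyond Gaussians: spectral methods for learning mixtures of heavy-tailed distributions. *COLT*.

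Coretto, P. and C. Hennig (2017). Consistency, breakdown robustness, and algorithms for robust improper maximum likelihood clustering. *J. Mach. Learn. Res.* 18(142).

Coretto, P. and C. Hennig (2023). Consistency for constrained maximum likelihood estimation and clustering based on mixtures of elliptically-symmetric distributions under general data generating processes. arXiv:2311.06108.

Csiszár, I. and G. Tusnády (1984). Information geometry and alternating minimization procedures. *Statist. Decisions*, Suppl. 1.

Dasgupta, A., J. Hopcroft, J. Kleinberg and M. Sandler (2005). On learning mixtures of heavy-tailed distributions. *FOCS*.

Devroye, L. and G. Lugosi (2001). *Combinatorial Methods in Density Estimation*. Springer.

Diaconis, P. and D. Freedman (1987). A dozen de Finetti-style results in search of a theory. *Ann. Inst. H. Poincaré* 23.

Diakonikolas, I., D. Kane and D. Kongsgaard (2020). List-decodable mean estimation via iterative multi-filtering. arXiv:2006.10715.

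Diakonikolas, I., D. Kane, J. Lee, A. Pensia and T. Pittas (2023). A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. arXiv:2305.00966.

Diakonikolas, I., D. Kane and A. Stewart (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*.

Diakonikolas, I., C. Tzamos and D. Kane (2023). A strongly polynomial algorithm for approximate Forster transforms and its application to halfspace learning. *STOC*. arXiv:2212.03008.

Feng, L. and D. Zhuang (2026). Semiparametric elliptical mixture clustering for high-dimensional data. arXiv:2605.08995.

Forster, J. (2002). A linear lower bound on the unbounded error probabilistic communication complexity. *J. Comput. System Sci.* 65.

García-Escudero, L., A. Gordaliza, C. Matrán and A. Mayo-Iscar (2008). A general trimming approach to robust cluster analysis. *Ann. Statist.* 36.

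Hennig, C. (2004). Breakdown points for maximum likelihood estimators of location-scale mixtures. *Ann. Statist.* 32.

Holzmann, H., A. Munk and T. Gneiting (2006). Identifiability of finite mixtures of elliptical distributions. *Scand. J. Statist.* 33.

Kalavasis, A., P. Kothari, S. Li and M. Zampetakis (2026). Learning mixture models via efficient high-dimensional sparse Fourier transforms. arXiv:2601.05157.

Liu, A. and A. Moitra (2021). Settling the robust learnability of mixtures of Gaussians. *STOC*.

Lu, K. (2021). Learning mixtures of elliptical distributions. MIT UROP+ report.

Moitra, A. and G. Valiant (2010). Settling the polynomial learnability of mixtures of Gaussians. *FOCS*.

Novikov, G. (2025). Nearly optimal robust covariance and scatter matrix estimation beyond Gaussians. arXiv:2502.06564.

Peel, D. and G. McLachlan (2000). Robust mixture modelling using the $t$ distribution. *Statist. Comput.* 10.

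Schoenberg, I. (1938). Metric spaces and completely monotone functions. *Ann. Math.* 39.

Sudan, M., L. Trevisan and S. Vadhan (2001). Pseudorandom generators without the XOR lemma. *J. Comput. System Sci.* 62.

van de Geer, S. (2000). *Empirical Processes in M-Estimation*. Cambridge University Press.
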